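\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bp}{\overline{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\bfE}{{\mathbf E}}
\newcommand{\bfP}{{\mathbf P}}
\newcommand{\bfQ}{{\mathbf Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}

\title[Gaussian fluctuations on Fano manifolds]{Bochner-Kodaira formula and Gaussian fluctuations around K\"ahler-Einstein metrics on Fano manifolds}
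\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive from the weighted Bochner-Kodaira formula an eigenvalue estimate on the $N$-fold product of a K\"ahler manifold which does not depend on $N$. We use it to prove a central limit theorem for Berman's canonical point process on a K\"ahler-Einstein Fano manifold without holomorphic vector fields. The covariance is $\Delta(\Delta-1)^{-1}$ and the rate is polynomial. The proof covers all negative temperatures in the Moser-Trudinger range on any polarized manifold, and shows how the fluctuations diverge along the potentials of holomorphic vector fields.
\end{abstract}

\maketitle

\section{Introduction}
The probabilistic approach to K\"ahler-Einstein metrics was introduced by Berman \cite{Ber17}, \cite{Ber18}. He attached a canonical random point process to a manifold with ample canonical bundle, and proved that the points equidistribute with respect to the K\"ahler-Einstein volume form. On a Fano manifold the same construction gives a Gibbs measure at negative temperature. The points attract each other, the density has poles, and even the finiteness of the total mass is a stability condition, called Gibbs stability. Berman conjectured that the K\"ahler-Einstein metric emerges in this case too. Beyond this law of large numbers lies the question of how the points fluctuate around the metric. In Berman's picture the K-energy is the rate functional, so one expects Gaussian fluctuations whose covariance is the inverse of its Hessian.

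In this paper we prove that this is the case. Let $M$ be a connected compact complex manifold of dimension $m$, and $(L,h)$ an Hermitian line bundle whose curvature $\omega=\ii g_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta\in 2\pi c_1(L)$ is a K\"ahler form. Put $\mu=\omega^m/\int_M\omega^m$. Let $s_1,\dots,s_N$ be an orthonormal basis of $E_k=H^0(M,L^k)$ for the $L^2(\mu)$-norm $\|\cdot\|$, and let $S=\det(s_j(x_i))$ be the Slater determinant on $M^N$. The Gibbs measure at inverse temperature $-\gamma<0$ is
\begin{equation}\label{gibbs}
\bfP_{k,\gamma}=\frac1{Z_{k,\gamma}}\,|S|^{-2\gamma/k}\mu^{\otimes N},\qquad Z_{k,\gamma}=\int_{M^N}|S|^{-2\gamma/k}\,d\mu^{\otimes N}.
\end{equation}
When $L=K_M^{-1}$ and $\Ric(\omega)=\omega$, the measure $\bfP_{k,1}$ is the {\it canonical point process}. The metric cancels out in its definition, so it depends only on the complex manifold $M$.

Let $\Delta=\bp^\ast\bp$ be the Laplacian on functions. For a real smooth function $w$ on $M$ we denote by $w_\lambda$ its component in the $\lambda$-eigenspace, and we put $W=\sum_{i=1}^Nw(x_i)$.

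\begin{theorem}\label{ThmA}
Let $(M,\omega)$ be a K\"ahler-Einstein Fano manifold without non-zero holomorphic vector fields. Then the canonical point process is defined for all large $k$, and for every real smooth function $w$ the random variable $N^{-1/2}(W-\bfE W)$ converges in law, as $k\to\infty$, to the centered Gaussian with variance
$$\sum_{\lambda>0}\frac{\lambda}{\lambda-1}\,\|w_\lambda\|^2=\int_Mw\,\Delta(\Delta-1)^{-1}w\,d\mu .$$
\end{theorem}

We deduce this from a quantitative statement for arbitrary $(M,L,h)$. Let $\cH$ be the set of real smooth functions $\chi$ with $\omega_\chi=\omega+\ii\partial\bp\chi\ge0$, and let
$$\cE(\chi)=\frac1{(m+1)\int_M\omega^m}\sum_{j=0}^m\int_M\chi\,\omega_\chi^j\wedge\omega^{m-j}$$
be the Monge-Amp\`ere energy. Our hypothesis is the Moser-Trudinger inequality without additive constant,
\begin{equation}\label{MT}
\log\int_Me^{-\gamma_0\chi}\,d\mu\le-\gamma_0\,\cE(\chi)\qquad\text{for all }\chi\in\cH .
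\end{equation}

\begin{theorem}\label{ThmB}
Suppose that \eqref{MT} holds for some $\gamma_0>0$. There is $\varepsilon=\varepsilon(m)>0$ such that, for all large $k$ and all $\gamma\in[k^{-\varepsilon},\gamma_0-k^{-\varepsilon}]$, we have $Z_{k,\gamma}<\infty$ and the following holds under $\bfP_{k,\gamma}$. For a real smooth function $w$ put
$$\sigma^2=\sum_{\lambda>0}\frac{\lambda}{\lambda-\gamma}\,\|w_\lambda\|^2 .$$
(1)\ \ $|N^{-1}\bfE W-\int_Mw\,d\mu|\le Ck^{-\varepsilon}$ and $|N^{-1}\Var W-\sigma^2|\le Ck^{-\varepsilon}$.\\
(2)\ \ The $1$-Wasserstein distance from the law of $N^{-1/2}(W-\bfE W)$ to the centered Gaussian with variance $\sigma^2$ is at most $Ck^{-\varepsilon}$.\\
Here $C$ is independent of $k$ and $\gamma$.
\end{theorem}

\begin{corollary}\label{CorC}
Let $M$ be a Fano manifold and $L=K_M^{-1}$.\\
(1)\ \ Suppose that $\Ric(\omega)=\gamma\omega+(1-\gamma)\omega_0$ for a K\"ahler form $\omega_0$ and some $0<\gamma<1$. Then the conclusions of Theorem \ref{ThmB} hold for this $\gamma$.\\
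(2)\ \ Suppose that $\Ric(\omega)=\omega$, and let $\gamma_k\to1$ with $1-\gamma_k\ge k^{-\varepsilon}$. Under $\bfP_{k,\gamma_k}$ the variable $(1-\gamma_k)^{1/2}N^{-1/2}(W-\bfE W)$ converges in law to the centered Gaussian with variance $\|w_1\|^2$. If $w_1=0$, then $N^{-1/2}(W-\bfE W)$ converges in law to the centered Gaussian with variance $\sum_{\lambda>1}\frac{\lambda}{\lambda-1}\|w_\lambda\|^2$.
\end{corollary}
\noindent
In (2) the eigenspace for $\lambda=1$ consists of the potentials of holomorphic vector fields. Thus these potentials are exactly the modes whose fluctuations exceed the order $\sqrt N$.

\begin{remark}
Berman \cite{BerDet} proved a central limit theorem for the determinantal process, which has density $|S|^2$, and asked about other powers of $|S|$. When $m=1$ the energy $\log|S|$ is essentially a sum of pair interactions. For pair interactions central limit theorems are known in the mean field regime \cite{BAB}, \cite{BG} and for the Coulomb gas \cite{LS}, \cite{BBNY}. When $m\ge2$ there is no such decomposition, and we know of no earlier fluctuation theorem at negative temperature.

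The finiteness of $Z_{k,1}$ and the law of large numbers are parts of Berman's conjecture \cite{Ber18}, see also \cite{XZ}. They were proved for log Fano curves in \cite{BerZeta}. In the converse direction, uniform Gibbs stability implies uniform K-stability \cite{FO}. We need both properties in a quantitative form, and we prove what we need in section 4.
\end{remark}

The starting point is the work of Futaki, Sun and Zhang \cite{FSZ}, which extends an estimate in \cite{Fut88}. They weight the Hodge Laplacian of a Fano manifold by the Ricci potential, read off a spectral gap from the Bochner-Kodaira formula, and use the gap to show that an error term vanishes. In the setting of Theorem \ref{ThmA}, $M^N$ is a Fano manifold and the logarithm of the Gibbs density plays the role of a Ricci potential. The error term is now the remainder in an integration by parts formula for $W$, a loop equation in the sense of \cite{Joh}. The gap bounds its variance by the weighted Ricci curvature in a single direction. Most of our work goes into showing that this curvature is $o(N)$.

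The sections are arranged as follows. In section 2, we prove the eigenvalue estimate on $M^N$ and bound the remainder. In section 3, we regularize the determinant and estimate its curvature. In section 4, we show that the regularization changes the Gibbs measure by a negligible amount. Section 5 combines these results to prove Theorem \ref{ThmB}. In section 6, we verify \eqref{MT} on Fano manifolds and obtain Theorem \ref{ThmA} and Corollary \ref{CorC}.

\section{Bochner-Kodaira formula and eigenvalue estimates on the product}
In sections 2 to 5 we assume \eqref{MT}, take $0<\gamma<\gamma_0$, and put
$$\kappa=\min(\gamma,\gamma_0-\gamma).$$
The letters $c$ and $C$ denote positive constants depending only on $(M,L,h)$ and $\gamma_0$, and in section 5 also on $w$. Expanding \eqref{MT} to second order at $\chi=0$ gives $\gamma_0\|u\|^2\le\|\bp u\|^2$ for $\int_Mu\,d\mu=0$. Hence the first non-zero eigenvalue of $\Delta$ satisfies
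\begin{equation}\label{lambda1}
\lambda_1\ge\gamma_0 .
\end{equation}

For a real $(1,1)$-form $\Omega=\ii\,\Omega_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta$ and a $(1,0)$-vector $V$ we write $\Omega[V]=\Omega_{\alpha\bar\beta}V^\alpha\overline{V^\beta}$. For a $(0,1)$-form $\eta$ we put $\eta^\sharp=g^{\alpha\bar\beta}\eta_{\bar\beta}\,\partial_\alpha$. On a compact K\"ahler manifold with a real smooth weight $f$, let $\bfE$ denote the integral against the probability measure proportional to $e^f$ times the volume form. Let $\Delta_f=\bp_f^\ast\bp$ be the weighted Laplacian on functions. The Bochner-Kodaira formula (\cite{FSZ}, section 2), applied to $\eta=\bp\varphi$ and integrated, reads
\begin{equation}\label{BK}
\bfE|\Delta_f\varphi|^2=\bfE\Big(|\nabla''\eta|^2+(\Ric-\ii\partial\bp f)[\eta^\sharp]\Big).
\end{equation}

We use it on $M^N$ with the product metric $\omega_N$ and $f=-\gamma\Phi$. Here $\Phi$ is any real smooth function with the following two properties, for some $0<\tau\le1$.
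\begin{enumerate}
\item[(a)] $\Omega:=\omega_N+\ii\partial\bp\Phi\ge0$.
\item[(b)] The oscillation of $\Phi$ in each variable $x_i$, the others being fixed, is at most $3\tau$.
\end{enumerate}
By (b), the conditional law of one or two of the points given the others has density $1+O(\tau)$ with respect to $\mu$ or $\mu^{\otimes2}$.

\begin{proposition}\label{gap}
There is $c>0$ such that, if $\tau\le c\kappa$, then
\begin{equation}\label{gap1}
\bfE|\Delta_f\varphi|^2\ge c\kappa\,\bfE|\bp\varphi|^2+\gamma\,\bfE\,\Omega[(\bp\varphi)^\sharp]
\end{equation}
for all complex-valued smooth functions $\varphi$ on $M^N$. In particular the first non-zero eigenvalue of $\Delta_f$ is at least $c\kappa$ for every $N$.
\end{proposition}
\begin{proof}
First let $\phi$ be a function on $M$, and put
$$q(\phi)=|\nabla''\bp\phi|^2+(\Ric(\omega)-\gamma\omega)[(\bp\phi)^\sharp].$$
By \eqref{BK} on $M$ with $f=0$ and by \eqref{lambda1},
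$$\int_Mq(\phi)\,d\mu=\|\Delta\phi\|^2-\gamma\|\bp\phi\|^2\ge\frac{\kappa}{\gamma_0}\|\Delta\phi\|^2,
\qquad \int_M(|q(\phi)|+|\bp\phi|^2)\,d\mu\le C\|\Delta\phi\|^2 .$$
Therefore, if $\rho=1+O(\tau)$ and $\tau/\kappa$ is small,
\begin{equation}\label{gap2}
\int_Mq(\phi)\,\rho\,d\mu\ge c\kappa\int_M|\bp\phi|^2\rho\,d\mu .
\end{equation}

On $M^N$ we have $\Ric-\ii\partial\bp f=(\Ric-\gamma\omega_N)+\gamma\Omega$. In \eqref{BK} we discard the components of $\nabla''\bp\varphi$ which involve two different factors. This leaves
$$\bfE|\Delta_f\varphi|^2\ge\sum_{i=1}^N\bfE\,q_i(\varphi)+\gamma\,\bfE\,\Omega[(\bp\varphi)^\sharp],$$
where $q_i$ is $q$ taken in the variable $x_i$. We condition the $i$-th term on the other variables and apply \eqref{gap2}. This gives \eqref{gap1}.
\end{proof}

For a real smooth function $u$ on $M$ let $v=(\bp u)^\sharp$, and let $V=(v(x_1),\dots,v(x_N))$ be the corresponding $(1,0)$-vector field on $M^N$. Put
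\begin{equation}\label{F}
F=V\Phi+\sum_{i=1}^Nu(x_i).
\end{equation}
The weighted divergence of $V$ is then
\begin{equation}\label{div}
\diver_fV=-\sum_i(\Delta u)(x_i)-\gamma V\Phi=-\sum_i(\Delta u-\gamma u)(x_i)-\gamma F .
\end{equation}
So $F$ is the remainder mentioned in the Introduction. We bound its variance by duality, in the manner of H\"ormander's $L^2$-estimate and of \cite{HS}.

\begin{proposition}\label{varF}
If $\tau\le c\kappa$ then
$$\bfE|\gamma F-\gamma\bfE F|^2\le C\kappa^{-1}N\tau\,\|u\|_{C^2}^2+\gamma\,\bfE\,\Omega[V].$$
\end{proposition}
\begin{proof}
Since $V^\alpha g_{\alpha\bar\beta}=\partial_{\bar\beta}\sum_iu(x_i)$, we have
$$\partial_{\bar\beta}F=\theta_{\bar\beta}+V^\alpha\Omega_{\alpha\bar\beta},\qquad\theta_{\bar\beta}:=(\partial_{\bar\beta}V^\alpha)\,\partial_\alpha\Phi .$$
Let $\phi$ be $\Phi$ regarded as a function of one variable $x_i$. Then $\Delta\phi\le m$ by (a), and (b) gives
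$$\int_M|\partial\phi|^2\,d\mu=\int_M(\phi-\min\phi)\,\Delta\phi\,d\mu\le3m\tau .$$
Hence $\bfE|\theta|^2\le CN\tau\|u\|_{C^2}^2$. Now solve $\Delta_f\varphi=F-\bfE F$. The Cauchy-Schwarz inequality, for the metric and for $\Omega\ge0$, together with \eqref{gap1} gives
$$\bfE|\Delta_f\varphi|^2=\bfE\langle\bp F,\bp\varphi\rangle\le\Big(\frac{\bfE|\theta|^2}{c\kappa}+\frac{\bfE\,\Omega[V]}{\gamma}\Big)^{1/2}\big(\bfE|\Delta_f\varphi|^2\big)^{1/2}.$$
The proposition follows.
\end{proof}

\section{Curvature of the regularized determinant}
From now on $k$ is large. We put
$$a=\frac1{3(m+1)(2m+4)(6m+4)},\qquad\tau=k^{-a},\qquad T=k\tau .$$
The value of $a$ will matter only in section 4. We use the Bergman kernel expansion \cite{Zel} in the form
\begin{equation}\label{TYZ}
\rho_k:=\sum_j|s_j|^2=N(1+O(k^{-1}))\quad\text{in }C^2(M).
\end{equation}

For $x\in M^N$ and $t\in[T,2T]^N$ define an Hermitian operator $A$ on $E_k$ and a function $\Phi$ by
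\begin{equation}\label{A}
\langle As,s\rangle=\|s\|^2+\sum_{i=1}^Ne^{t_i}|s(x_i)|^2,\qquad\Phi=\frac1k\log\det A .
\end{equation}
Thus $A=I+R^\ast R$, where $R$ is the square matrix $(e^{t_i/2}s_j(x_i))$ written in unit frames of $L^k$ at the $x_i$. Note that
\begin{equation}\label{RS}
\det R^\ast R=e^{t_1+\dots+t_N}|S|^2 .
\end{equation}
This is the usual regularization of a determinant in random matrix theory, except that each row has its own parameter. Let $\nu$ be the product of $\mu$ and the uniform probability measure on $[T,2T]$, and write $y_i=(x_i,t_i)$. We denote by $\bfQ$ the probability measure proportional to $e^{-\gamma\Phi}\nu^{\otimes N}$. Its conditional law given $t$ is the measure $\bfQ_t$ on $M^N$ proportional to $e^{-\gamma\Phi}\mu^{\otimes N}$. We also put
$$\Pi=(I+RR^\ast)^{-1},\qquad\text{so that}\quad\tr\Pi=\tr A^{-1},\quad I-R^\ast\Pi R=A^{-1}.$$

\begin{lemma}\label{curv}
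For each $t$ the function $\Phi$ satisfies (a) and (b). For a $(1,0)$-vector $V=(V_1,\dots,V_N)$ on $M^N$ we have
\begin{equation}\label{curv1}
\Omega[V]=\sum_i\Pi_{ii}|V_i|^2+\frac1k\tr(\Pi\dot RA^{-1}\dot R^\ast),\qquad\dot R=\big(e^{t_i/2}\nabla_{V_i}s_j(x_i)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $A_i\ge I$ be obtained by omitting the $i$-th point in \eqref{A}, and let $R_i$ be the $i$-th row of $R$. Then
\begin{equation}\label{rank1}
1\le\frac{\det A}{\det A_i}=1+R_iA_i^{-1}R_i^\ast\le1+e^{2T}\sup\rho_k\le e^{3T},
\end{equation}
which gives (b). Near $x_i$ choose a holomorphic frame of $L$ with squared norm $e^{-\phi_i}$, where $\phi_i$ and $d\phi_i$ vanish at $x_i$. In these frames $R$ extends to a holomorphic matrix, and
$$\Phi+\sum_i\phi_i=\frac1k\log\det\big(\diag(e^{k\phi_i})+RR^\ast\big).$$
The left hand side is a local potential of $\Omega$. Differentiating along $V$ and $\overline V$ at $x$ we get
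$$k\,\Omega[V]=\tr\Pi\big(k\diag(|V_i|^2)+\dot R\dot R^\ast\big)-\tr(\Pi\dot RR^\ast\Pi R\dot R^\ast).$$
This is \eqref{curv1}, and (a) follows from it.
\end{proof}

We return to $V=(v(x_1),\dots,v(x_N))$ with $v=(\bp u)^\sharp$. The aim of this section is the following estimate.

\begin{proposition}\label{ricci}
If $\|u\|_{C^2}\le1$ then
$$\int\Omega[V]\,d\bfQ\le CN\tau+k^C\int\tr A^{-1}\,d\bfQ .$$
\end{proposition}

We first show that $\nabla_vs+kus$ is close to a holomorphic section near the zeros of $s$. Put $b=1/T$. Let $s\in E_k$ have a smooth reduced divisor, which is the case for almost every $s$. Then $|s|^{2b-2}$ is integrable. Let $\xi_s$ be the orthogonal projection of $\nabla_vs+kus$ onto $E_k$ in $L^2(|s|^{2b-2}\mu)$, and write
\begin{equation}\label{split}
\nabla_vs+kus=\xi_s+r_s .
\end{equation}
Both terms depend measurably on $s$.

\begin{lemma}\label{horm}
If $\|u\|_{C^2}\le1$ then
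$$\int_M|r_s|^2|s|^{2b-2}\,d\mu\le CT^2\|s\|^{2b},\qquad\|\xi_s\|\le k^C\|s\| .$$
\end{lemma}
\begin{proof}
From $\partial_{\bar\beta}\nabla_\alpha s=-kg_{\alpha\bar\beta}s$ and $v^\alpha g_{\alpha\bar\beta}=\partial_{\bar\beta}u$ we obtain
$$\partial_{\bar\beta}(\nabla_vs+kus)=(\partial_{\bar\beta}v^\alpha)\nabla_\alpha s .$$
The singular metric $|s|^{2b-2}h^k$ on $L^k$ has curvature at least $bk\,\omega$. Since $bk=k^a$ is large, $bk\,\omega+\Ric(\omega)\ge\frac12bk\,\omega$. H\"ormander's estimate for singular metrics \cite{Dem} bounds the minimal solution $r_s$ by
\begin{equation}\label{horm1}
\int_M|r_s|^2|s|^{2b-2}\,d\mu\le\frac C{bk}\int_M|\nabla s|^2|s|^{2b-2}\,d\mu .
\end{equation}
We have $-\Delta|s|^2=|\nabla s|^2-mk|s|^2$ and $|\partial|s|^2|^2=|s|^2|\nabla s|^2$. Hence for $\delta>0$
$$-\Delta(|s|^2+\delta)^b\ge b^2(|s|^2+\delta)^{b-1}|\nabla s|^2-bmk\,(|s|^2+\delta)^b .$$
Integrating and letting $\delta\to0$, we see that the last integral in \eqref{horm1} is at most $\frac{mk}b\int_M|s|^{2b}d\mu\le\frac{mk}b\|s\|^{2b}$. This proves the first inequality. Since $\sup|s|^2\le CN\|s\|^2$, it implies $\|r_s\|\le k^C\|s\|$. The second inequality now follows from \eqref{split} and $\|\nabla s\|^2=mk\|s\|^2$.
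\end{proof}

\begin{proof}[Proof of Proposition \ref{ricci}]
The first term of \eqref{curv1} is at most $C\tr A^{-1}$. To treat the second, given $y$, let $s$ be a complex Gaussian vector in $E_k$ with covariance $A^{-1}$, and denote by $\bfE_s$ the expectation over $s$. Then
$$\tr(\Pi\dot RA^{-1}\dot R^\ast)=\bfE_s\langle\Pi\dot Rs,\dot Rs\rangle .$$
By \eqref{split},
$$\dot Rs=\zeta+R\xi_s-kURs,\qquad\zeta_i:=e^{t_i/2}r_s(x_i),\quad U:=\diag(u(x_i)).$$
Since $R^\ast\Pi R\le I$ and $RA^{-1}R^\ast\le I$, Lemma \ref{horm} gives
$$\bfE_s\langle\Pi R\xi_s,R\xi_s\rangle\le k^C\bfE_s\|s\|^2=k^C\tr A^{-1},\qquad
\bfE_s\langle\Pi URs,URs\rangle\le\tr A^{-1}.$$
So it is enough to prove
\begin{equation}\label{goal}
\sum_{i,j}\widehat{\bfE}\big(\overline{\zeta_i}\,\Pi_{ij}\,\zeta_j\big)\le CNT,
\end{equation}
where $\widehat{\bfE}$ refers to the joint law of $(y,s)$. With $Z'=\int(\det A)^{-\gamma/k}d\nu^{\otimes N}$, this law is
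\begin{equation}\label{joint}
\frac{1}{\pi^NZ'}\,(\det A)^{1-\gamma/k}\,e^{-\|s\|^2}\,ds\ \prod_{i=1}^N\exp\big(-e^{t_i}|s(x_i)|^2\big)\,d\nu(y_i).
\end{equation}
It is symmetric in the $y_i$.

We claim that the terms with $i\ne j$ in \eqref{goal} are non-positive. Fix $s$ and $y_3,\dots,y_N$. Let $A_{12}$ be obtained by omitting the first two points in \eqref{A}, and let $K$ be the $2\times2$ matrix with entries $K_{ij}=R_iA_{12}^{-1}R_j^\ast$. By the Schur complement formula, $\det A=\det A_{12}\det(I+K)$ and the upper left $2\times2$ block of $\Pi$ is $(I+K)^{-1}$. Hence
\begin{align*}
(\det A)^{1-\gamma/k}\,\overline{\zeta_1}\,\Pi_{12}\,\zeta_2
&=-(\det A_{12})^{1-\gamma/k}\ \overline{\zeta_1}K_{12}\zeta_2\,\det(I+K)^{-\gamma/k},\\
\det(I+K)^{-\gamma/k}&=\sum_{p\ge0}c_p\,\frac{|K_{12}|^{2p}}{\big((1+K_{11})(1+K_{22})\big)^{p+\gamma/k}} .
\end{align*}
Here the $c_p$ are the Taylor coefficients of $(1-z)^{-\gamma/k}$. They are positive because $\gamma>0$. The series converges uniformly because $|K_{12}|^2\le K_{11}K_{22}$ and the $K_{ii}$ are bounded. As functions of $(y_1,y_2)$, both $\overline{\zeta_1}K_{12}\zeta_2$ and $|K_{12}|^2$ are independent of the frames and are positive semi-definite kernels. By the Schur product theorem, so is $\overline{\zeta_1}K_{12}\zeta_2\det(I+K)^{-\gamma/k}$. In \eqref{joint} this kernel is integrated against the product of a positive measure with itself, so its integral is non-negative. The claim follows.

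For the diagonal terms we use $\Pi_{11}=\det A_1/\det A$. By \eqref{rank1} we may replace $(\det A)^{-\gamma/k}$ by $(\det A_1)^{-\gamma/k}$ in \eqref{joint} and in $Z'$, at the cost of a factor $e^{3\gamma\tau}\le C$. Let $\bfE'_s$ be the expectation over a Gaussian $s$ with covariance $A_1^{-1}$, which does not involve $y_1$. We obtain
$$\widehat{\bfE}\big(\Pi_{11}|\zeta_1|^2\big)\le C\sup_{y_2,\dots,y_N}\bfE'_s\int_M|r_s|^2\Big(\frac1T\int_T^{2T}e^{t_1}\exp(-e^{t_1}|s|^2)\,dt_1\Big)d\mu .$$
The expression in the large parentheses is at most
$$\frac1T\min(|s|^{-2},e^{2T})\le\frac1T\,|s|^{2b-2}e^{2Tb}=\frac{e^2}T\,|s|^{2b-2}.$$
By Lemma \ref{horm} and $A_1\ge I$,
$$\widehat{\bfE}\big(\Pi_{11}|\zeta_1|^2\big)\le CT\sup\bfE'_s\|s\|^{2b}\le CT\,N^{1/T}\le CT .$$
This proves \eqref{goal}, and with it Proposition \ref{ricci}.
\end{proof}

\section{Comparison with the Gibbs measure}
In this section we show that $\bfQ_t$ is very close to $\bfP_{k,\gamma}$. We write $O(k^{-\infty})$ for a quantity which is $O(k^{-j})$ for every $j$, uniformly in $t$ and $\gamma$.

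\begin{proposition}\label{compare}
If $\kappa\ge k^{-a}$ and $k$ is large, then $Z_{k,\gamma}<\infty$. Moreover the total variation distance between $\bfP_{k,\gamma}$ and $\bfQ_t$ is $O(k^{-\infty})$, and $\int\tr A^{-1}\,d\bfQ_t=O(k^{-\infty})$.
\end{proposition}

We begin with some energy inequalities. Let $\cH_0=\{\chi\in\cH\ |\ \sup\chi=0\}$, and let $J(\chi)=\int_M\chi\,d\mu-\cE(\chi)\ge0$ be Aubin's functional. For $\chi\in\cH_0$ we have $\cE(\chi)\le0$ and
\begin{equation}\label{EJ}
|\cE(\chi)|\le J(\chi)+C,\qquad|\cE(\chi)|\le CJ(\chi)^{1/(m+2)}\quad\text{if }J(\chi)\le1 .
\end{equation}
The first inequality is the standard bound on $\bar\chi=\int_M\chi\,d\mu$. For the second, note that $J(\chi)\ge c\|\bp\chi\|^2\ge c\|\chi-\bar\chi\|^2$. The sub-mean value inequality on a small ball of radius $r$ about a maximum point gives $-\bar\chi\le Cr^2+Cr^{-m}J(\chi)^{1/2}$, and we take $r^{m+2}=cJ(\chi)^{1/2}$.

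The Moser-Trudinger inequality of Berman and Berndtsson (\cite{BB}, Theorem 1.1) holds on every polarized manifold. It implies
\begin{equation}\label{BBineq}
\log\int_Me^{-q\chi}\,d\mu\le C\big(q^{m+1}|\cE(\chi)|+\log q\big)\qquad(\chi\in\cH_0,\ q\ge2).
\end{equation}
Finally put $\gamma_1=(\gamma+\gamma_0)/2$ and $\vartheta=\gamma_1/\gamma_0$. We apply \eqref{MT} to $\vartheta\chi$ and use Ding's inequality $J(\vartheta\chi)\le\vartheta^{1+1/m}J(\chi)$ from \cite{Ding}. This gives
\begin{equation}\label{gain}
\frac1{\gamma_1}\log\int_Me^{-\gamma_1\chi}\,d\mu\le-\bar\chi+\vartheta^{1/m}J(\chi)\le|\cE(\chi)|-c\kappa J(\chi)\qquad(\chi\in\cH_0).
\end{equation}

Put $\ell=\lfloor k^{1/(6m+4)}\rfloor$. The next lemma is a discrete form of Demailly's approximation at level $\ell$.

\begin{lemma}\label{net}
There are an integer $\ell_0$ independent of $k$ and a countable set $\cF\subset\cH_0$ with the following properties.\\
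(1)\ \ For $\chi\in\cF$ the function $e^{\ell\chi}$ is $C\sqrt\ell$-Lipschitz.\\
(2)\ \ For $r\ge0$, at most $\exp(\sqrt k\,(1+r))$ elements of $\cF$ satisfy $J(\chi)\le r$.\\
(3)\ \ Let $\psi$ be $\omega$-plurisubharmonic with $\sup\psi=0$ and $e^{-\ell\psi}$ integrable. Then there is $\chi\in\cF$ such that
\begin{equation}\label{approx}
\psi\le\chi+C\,\frac{\log\ell}\ell,\qquad\int_Me^{\ell\chi-(\ell-\ell_0)\psi}\,d\mu\le C\ell^m .
\end{equation}
\end{lemma}
\begin{proof}
Let $\cK$ be the set of finite sums $B=\sum|\sigma_j|^2$ with $\sigma_j\in E_\ell$, $\max B=1$ and $\min B>0$. These functions are $C\sqrt\ell$-Lipschitz, by the Cauchy estimate on balls of radius $\ell^{-1/2}$. They lie in the unit ball, for the sup norm, of a real vector space of dimension at most $C\ell^{2m}$. For an integer $p\ge1$ let $\cK_p\subset\cK$ be defined by $e^{-p}<\min B\le e^{1-p}$. Choose a maximal $\frac12e^{-p}$-separated subset $\cK'_p$ of $\cK_p$. It has at most $\exp(Cp\,\ell^{2m})$ elements, and for each $B\in\cK_p$ it contains some $B'$ with $\frac12B\le B'\le2B$. Let $\cF$ consist of the functions $\frac1\ell\log B'$ with $B'\in\bigcup_p\cK'_p$. Then (1) holds.

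If $B'=e^{\ell\chi}\in\cK'_p$, then $B'\le2e^{1-p}$ on a ball of radius $ce^{-p}\ell^{-1/2}$. Hence $\int_Me^{-(2m+1)\ell\chi}d\mu\ge ce^p\ell^{-m}$. By \eqref{BBineq} and \eqref{EJ} we get $p\le C\ell^{m+1}(1+J(\chi))$. Since $\ell^{3m+2}\le\sqrt k$, this proves (2) for large $k$.

For (3), let $B_\psi=\sum|\sigma_j|^2$, where the $\sigma_j$ form an orthonormal basis of $E_\ell$ in $L^2(e^{-(\ell-\ell_0)\psi}\mu)$. Then $\int_MB_\psi e^{-(\ell-\ell_0)\psi}d\mu=\dim E_\ell$, and $0<B_\psi\le\rho_\ell\le C\ell^m$ because $\psi\le0$. Take $\ell_0$ so that $L^{\ell_0}\otimes K_M^{-1}$ is sufficiently positive. The Ohsawa-Takegoshi theorem for extension from a point \cite{Dem} then gives $B_\psi\ge ce^{(\ell-\ell_0)\psi}\ge ce^{\ell\psi}$, with $c$ independent of $\ell$ and $\psi$. In particular $\max B_\psi\ge c$. The function $B'$ associated with $B=B_\psi/\max B_\psi$ satisfies \eqref{approx}.
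\end{proof}

We will use the second inequality of \eqref{approx} through H\"older's inequality. If $0<q<q'$ and $\ell(1-q/q')\ge\ell_0+q$, it gives
\begin{equation}\label{holder}
\frac{1-\ell_0/\ell}{q}\,\log\int_Me^{-q\psi}\,d\mu\le\frac1{q'}\log\int_Me^{-q'\chi}\,d\mu+C\,\frac{\log\ell}\ell .
\end{equation}

For $\chi\in\cF$ consider the norm $\|\sigma\|_\chi^2=\int_M|\sigma|^2e^{-k\chi}d\mu$ on $E_k$. Let $e^{kNd(\chi)}$ be the Gram determinant of $s_1,\dots,s_N$ for this norm. The convexity argument in the next lemma is taken from \cite{Don} and \cite{BBGZ}, section 7.

\begin{lemma}\label{gram}
For $\chi\in\cF$ we have $d(\chi)\ge(1-C\ell/k)\,|\cE(\chi)|-Ck^{-1}\log k$.
\end{lemma}
\begin{proof}
After a unitary change of basis the $s_j$ are orthogonal for $\|\cdot\|_\chi$, with $\|s_j\|_\chi^2=e^{kd_j}$. Then $d_j\ge0$ and $d(\chi)=N^{-1}\sum d_j$. For $0\le z\le1$ put $\chi_z=\frac1k\log\sum_je^{-kzd_j}|s_j|^2$. This path is a subgeodesic, so $\cE(\chi_z)$ is convex in $z$. By \eqref{TYZ}, $\chi_0\ge0$ and
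$$\frac d{dz}\Big|_{z=0}\cE(\chi_z)=-\sum_jd_j\int_M\frac{|s_j|^2}{\rho_k}\,\frac{\omega_{\chi_0}^m}{\int_M\omega^m}\ge-(1+C/k)\,d(\chi).$$
Hence $\cE(\chi_1)\ge-(1+C/k)\,d(\chi)$.

Fix $x\in M$ and put $r=k^{-2}e^{\ell\chi(x)}$. By Lemma \ref{net} (1) we have $k\chi\le k\chi(x)+1$ on the ball of radius $r$ about $x$. The sub-mean value inequality gives $|\sigma(x)|^2\le Cr^{-2m}e^{k\chi(x)}\|\sigma\|_\chi^2$ for all $\sigma\in E_k$. This means
$$\chi_1\le\vartheta\chi+Ck^{-1}\log k,\qquad\text{where now }\vartheta=1-2m\ell/k .$$
Since $\chi\le0$ and $\omega_{\vartheta\chi}\ge\vartheta\omega_\chi$, we have $\cE(\vartheta\chi)\le\vartheta^{m+1}\cE(\chi)$. The lemma follows from the monotonicity of $\cE$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
For almost every $x'=(x_1,\dots,x_{N-1})$ the sections of $L^k$ vanishing at $x'$ form a line, whose divisor is smooth and reduced. Indeed this condition is Zariski open. It is non-empty because a section vanishing on a smooth member of $|L^k|$ is a constant multiple of its defining section. Let $s$ span this line, with $\sup|s|=1$, and put $\psi=\frac1k\log|s|^2$. Then $e^{-\ell\psi}$ is integrable. For $\chi\in\cF$ let $D_\chi\subset M^N$ be the set where $\psi$ satisfies \eqref{approx}. These sets are defined by conditions on $x'$ alone, and they cover $M^N$ up to a null set.

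We estimate the contribution of $D_\chi$ to $Z_{k,\gamma}$. Put
$$B_j(x)=\sup\big\{|\sigma(x)|^2\ \big|\ \sigma\in E_k,\ \|\sigma\|_\chi=1,\ \sigma(x_1)=\dots=\sigma(x_{j-1})=0\big\}.$$
The Gram-Schmidt process applied to the evaluations at $x_1,\dots,x_N$ gives
\begin{equation}\label{chain}
|S|^2=e^{kNd(\chi)}\prod_{j=1}^NB_j(x_j).
\end{equation}
The section $s/\|s\|_\chi$ competes in the definition of every $B_j$. By the first inequality of \eqref{approx}, on $D_\chi$ we therefore have $\frac1k\log B_j\ge\psi-C\ell^{-1}\log\ell$. Since $\kappa\ge k^{-a}\ge\ell^{-1/4}$, we can use \eqref{holder} with $(q,q')=(\gamma,\gamma_1)$. Together with \eqref{gain} it shows that, on $D_\chi$ and for all $j$,
\begin{equation}\label{step}
\frac1\gamma\log\int_MB_j^{-\gamma/k}\,d\mu\le\Big(1+\frac C\ell\Big)|\cE(\chi)|-c\kappa J(\chi)+C\,\frac{\log\ell}\ell .
\end{equation}
The $j$-th inequality \eqref{step} is a condition on $x_1,\dots,x_{j-1}$ only. We enlarge $D_\chi$ to the set where all these inequalities hold, insert \eqref{chain}, and integrate over $x_N,x_{N-1},\dots,x_1$ in this order. The leading terms $|\cE(\chi)|$ cancel by Lemma \ref{gram}. Using \eqref{EJ}, $\kappa\ge\ell^{-1/4}$ and $\log N!\le CN\log k$, we obtain
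\begin{equation}\label{cell}
(N!)^{\gamma/k}\int_{D_\chi}|S|^{-2\gamma/k}\,d\mu^{\otimes N}\le\exp\Big(\gamma N\Big(-c\kappa J(\chi)+C\,\frac{\log\ell}\ell\Big)\Big).
\end{equation}

Suppose that $j\ell^{-1/2}\le J(\chi)<(j+1)\ell^{-1/2}$ for an integer $j\ge1$. Then $\kappa J(\chi)\ge\ell^{-3/4}$, so the first term in the exponent dominates. As $\gamma\ge\kappa$, the right hand side of \eqref{cell} is at most $\exp(-cjN/\ell)\le\exp(-cjk^{9/10})$. By Lemma \ref{net} (2) there are at most $\exp(3j\sqrt k)$ such $\chi$. So the sum of \eqref{cell} over all $\chi$ with $J(\chi)\ge\ell^{-1/2}$ is $O(k^{-\infty})$. The remaining $\chi$ are finite in number, and hence $Z_{k,\gamma}<\infty$. Also $\int|S|^2d\mu^{\otimes N}=N!$, so Jensen's inequality gives $Z_{k,\gamma}\ge(N!)^{-\gamma/k}$. Thus, outside a set of $\bfP_{k,\gamma}$-probability $O(k^{-\infty})$, the function $\psi$ satisfies \eqref{approx} for some $\chi$ with $J(\chi)<\ell^{-1/2}$.

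Fix such an $x'$ and put $q=k^{2a}$. By \eqref{EJ} and the choice of $a$ we have $q^{m+1}|\cE(\chi)|\le C$. Then \eqref{BBineq} and \eqref{holder} with $q'=2q$ give $\int_Me^{-q\psi}d\mu\le k^C$. The conditional law of $x_N$ is proportional to $e^{-\gamma\psi}\mu$, with normalizing integral at least $1$. Hence
$$\bfP_{k,\gamma}\big(\psi(x_N)<-\tau/2\ \big|\ x'\big)\le k^Ce^{-(q-\gamma)\tau/2}=O(k^{-\infty}).$$

Let $\sigma_i\in E_k$ vanish at $x_j$ for all $j\ne i$, with $|\sigma_i(x_i)|=1$. Then $\|\sigma_N\|^2\le e^{-k\psi(x_N)}$. By symmetry, $\|\sigma_i\|^2\le e^{T/2}$ for all $i$ with probability $1-O(k^{-\infty})$. On this event
\begin{equation}\label{small}
\tr A^{-1}\le\tr(R^\ast R)^{-1}=\sum_ie^{-t_i}\|\sigma_i\|^2\le Ne^{-T/2}.
\end{equation}
By \eqref{RS}, the density of $\bfQ_t$ with respect to $\bfP_{k,\gamma}$ is proportional to $\det(I+(R^\ast R)^{-1})^{-\gamma/k}$. This function takes values in $[0,1]$, and it is $1-O(k^{-\infty})$ where \eqref{small} holds. The bound on the total variation follows. The last assertion follows from this bound, \eqref{small} and $\tr A^{-1}\le N$.
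\end{proof}

\section{Fluctuations of linear statistics}
We now turn \eqref{div} into an approximate Gaussian integration by parts formula. Stein's method was combined with loop equations in this way in \cite{LLW}.

\begin{proof}[Proof of Theorem \ref{ThmB}]
Put $\varepsilon=a/6$. Then $\kappa\ge k^{-\varepsilon}$, so Propositions \ref{varF} and \ref{compare} apply for large $k$. In particular $Z_{k,\gamma}<\infty$. Since $|W|\le CN$, Proposition \ref{compare} shows that it suffices to prove (1) and (2) under $\bfQ_t$ for a single value of $t$.

We may assume that $\int_Mw\,d\mu=0$ and $w\ne0$. By \eqref{lambda1} there is a unique real function $u$ of mean zero with
$$\Delta u-\gamma u=w .$$
We have $\|u\|\le\|w\|/\kappa$, so $\|u\|_{C^2}\le C/\kappa$ by elliptic regularity. With $v=(\bp u)^\sharp$,
$$\int_Mv(w)\,d\mu=\int_Mw\,\Delta u\,d\mu=\sigma^2,\qquad\|w\|^2\le\sigma^2\le C/\kappa .$$
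Propositions \ref{ricci} and \ref{compare} give $\int\Omega[V]\,d\bfQ\le C\kappa^{-2}N\tau$. We choose $t$ so that the same bound holds for $\bfQ_t$, and we write $\bfE$ for the expectation under $\bfQ_t$. Put
$$Y=\frac{W-\bfE W}{\sqrt N},\qquad X=\frac{\gamma(F-\bfE F)}{\sqrt N},\qquad\Sigma=\frac1N\sum_iv(w)(x_i).$$
Proposition \ref{varF} gives $\bfE|X|^2\le C\kappa^{-3}\tau$. The one-point and two-point marginals of $\bfQ_t$ have density $1+O(\tau)$. This proves the first inequality in (1), and it also gives
$$\bfE|\Sigma-\sigma^2|^2\le C\kappa^{-2}(\tau+N^{-1})\le C\kappa^{-3}\tau .$$

For a $C^1$ function $G$ on $M^N$, the divergence theorem and \eqref{div} give $\bfE(VG)=\bfE\big(G\,(W+\gamma F)\big)$. Taking $G=1$ shows that $W+\gamma F=\sqrt N\,(Y+X)$. Taking $G=\varphi(Y)$ with $\varphi\in C^1({\mathbf R})$ then yields
$$\bfE\big(\varphi'(Y)\,\Sigma\big)=\bfE\big(\varphi(Y)(Y+X)\big).$$
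Consequently
\begin{equation}\label{stein}
\big|\bfE\big(\sigma^2\varphi'(Y)-Y\varphi(Y)\big)\big|\le C\kappa^{-3/2}\tau^{1/2}\big(\bfE|\varphi(Y)|^2+\bfE|\varphi'(Y)|^2\big)^{1/2}.
\end{equation}

For $\varphi(y)=y$ this first gives $\bfE Y^2\le C/\kappa$, and then
$$|\bfE Y^2-\sigma^2|\le C\kappa^{-2}\tau^{1/2}\le Ck^{-\varepsilon}.$$
So (1) holds. Next let $H$ be a $1$-Lipschitz function on ${\mathbf R}$, with mean $\overline H$ under the centered Gaussian of variance $\sigma^2$. Stein's equation $\sigma^2\varphi'(y)-y\varphi(y)=H(y)-\overline H$ has a $C^1$ solution with $|\varphi|\le2$ and $|\varphi'|\le1/\sigma$. This is \cite{CGS}, Lemma 2.4, after rescaling. By \eqref{stein}, $|\bfE H(Y)-\overline H|\le Ck^{-\varepsilon}$. Taking the supremum over $H$ proves (2).
\end{proof}

\section{Moser-Trudinger exponents of Fano manifolds}
In this section $M$ is Fano and $L=K_M^{-1}$. To reach $\gamma=1$ we need \eqref{MT} with an exponent larger than $1$. The next lemma is a consequence of known results, and we include the argument. It uses \eqref{EJ} and \eqref{BBineq}, which do not depend on \eqref{MT}.

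\begin{lemma}\label{beyond}
If $\Ric(\omega)=\omega$ and $M$ has no non-zero holomorphic vector field, then \eqref{MT} holds for some $\gamma_0>1$.
\end{lemma}
\begin{proof}
Put $D_\gamma(\chi)=-\cE(\chi)-\frac1\gamma\log\int_Me^{-\gamma\chi}d\mu$. We must show that $D_\gamma\ge0$ for some $\gamma>1$. By \cite{PSSW}, Theorem 1, we have $D_1\ge cJ-C$. For $\chi\in\cH_0$ the function $\gamma\mapsto\log\int_Me^{-\gamma\chi}d\mu$ is convex and non-negative. So \eqref{BBineq} with $q=2$ and \eqref{EJ} give
$$D_\gamma\ge D_1-C(\gamma-1)(J+1)\ge\tfrac c2\,J-C$$
for all $\gamma\ge1$ close to $1$. These inequalities extend to potentials of finite energy by decreasing approximation.

We use the variational method of \cite{BBGZ}, \cite{Ber13}. The sup-normalized potentials with $J\le C$ form a compact set in $L^1$. On this set $\cE$ is upper semi-continuous, and $\int_Me^{-\gamma\chi}d\mu$ is continuous by \eqref{BBineq}. Hence $D_\gamma$ has a minimizer $\chi_\gamma$, with $J(\chi_\gamma)\le C$. After adding a constant it solves the Euler-Lagrange equation
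\begin{equation}\label{MA}
\omega_{\chi_\gamma}^m=e^{-\gamma\chi_\gamma}\omega^m .
\end{equation}
By \eqref{BBineq} the added constant is bounded, and the right hand side is bounded in $L^2$. Thus $\chi_\gamma$ is uniformly bounded by \cite{Kol}, and smooth by \cite{ST}. The estimates of Aubin and Yau then bound all its derivatives uniformly.

As $\gamma\to1$, every smooth limit of $\chi_\gamma$ solves \eqref{MA} with $\gamma=1$. By the uniqueness theorem \cite{BM} the limit is $0$. The linearization of \eqref{MA} at $\gamma=1$, $\chi=0$ is $1-\Delta$. It is invertible, because an eigenfunction with eigenvalue $1$ would give a holomorphic vector field (\cite{FSZ}, Corollary 1.3). Since $0$ solves \eqref{MA} for every $\gamma$, the implicit function theorem shows that $\chi_\gamma=0$ for $\gamma$ close to $1$. Hence $D_\gamma\ge D_\gamma(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
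By Lemma \ref{beyond} we can apply Theorem \ref{ThmB} with $\gamma=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
If $\Ric(\omega)\ge\gamma_0\omega$ with $\gamma_0>0$, then \eqref{MT} holds. Indeed $\omega$ is then a twisted K\"ahler-Einstein metric with the semi-positive twisting form $\Ric(\omega)-\gamma_0\omega$. Such a metric minimizes the twisted Ding functional $D_{\gamma_0}$, by Berndtsson's convexity theorem \cite{Bern}. The untwisted case is due to Ding and Tian \cite{DT}.

In (1) we have $\Ric(\omega)\ge\gamma_0\omega$ for some $\gamma_0>\gamma$, so Theorem \ref{ThmB} applies. In (2) we take $\gamma_0=1$. Then $(1-\gamma_k)\sigma^2\to\|w_1\|^2$, and $\sigma^2\to\sum_{\lambda>1}\frac\lambda{\lambda-1}\|w_\lambda\|^2$ if $w_1=0$. Both assertions follow from Theorem \ref{ThmB} (2).
\end{proof}

In Corollary \ref{CorC} (1), let $h_0$ be a metric on $K_M^{-1}$ with curvature $\omega_0$, and $dV_0$ the corresponding volume form. Then $\bfP_{k,\gamma}$ is proportional to $|S|_{h_0}^{-2\gamma/k}dV_0^{\otimes N}$. So it is Berman's Gibbs measure along Aubin's continuity path, and it can be written down without knowing $\omega$.

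When $M$ has holomorphic vector fields, a point process at $\gamma=1$ is defined in \cite{ABS} by imposing a moment map constraint. Corollary \ref{CorC} (2) suggests that its covariance is $\Delta(\Delta-1)^{-1}$ on the eigenspaces with $\lambda>1$. We have not proved this, since the gap in Proposition \ref{gap} closes at $\gamma=1$ in that case.

\end{document}
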